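# Potential big $R=\mathbb T$ theorems for unitary groups without residual hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime and $F$ a CM field not contained in $F^+(\zeta_p)$. Let $\bar r$ be an odd conjugate self-dual mod $p$ Galois representation of any rank $n\ge2$. Nothing is assumed about its image, its local behaviour or its automorphy. We prove that, after a finite totally real base change, the universal lifting ring of $\bar r$ is a reduced flat complete intersection of the expected dimension, all of whose primes are pro-modular. Hence every finitely ramified, odd, conjugate self-dual $p$-adic representation of $G_F$, de Rham or not, is potentially a point of a big Hecke algebra. This applies to every abelian variety over a totally real field. The proof replaces residual irreducibility by flags in general position at the $p$-adic places. It replaces Washington's theorem by a construction of $p$-extensions over which a Selmer group is small compared with the degree.

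## 1. Introduction

A $p$-adic Galois representation that is not de Rham cannot be attached to a classical automorphic form. If it is odd, one still expects it to be a point of a big Hecke algebra. Such a representation is called *pro-modular*. A big $R=\mathbb T$ theorem asserts that an entire deformation space, with no condition at $p$, is pro-modular.

There are two parts to such a theorem. One must find an automorphic point on each irreducible component, and one must show that the automorphic points then fill the component. The infinite fern deals with the second part. The first part is where hypotheses on the residual representation have been needed. This article removes them, in every rank, at the cost of a finite base change.

### Motivation

Building on Skinner–Wiles [SW] and Pan [Pan], Zhang proved the following result in rank two.

**Theorem 1.0.1** (Zhang [Zha24]). *Let $K$ be an abelian totally real field in which $p$ splits completely. Let $\chi$ be a totally odd de Rham character whose reduction extends to $G_{\mathbb Q}$ and differs from $1$ and $\bar\epsilon^{-1}$ at each $v\mid p$. Over a suitable abelian extension $K_1$, every component of dimension at least $1+2[K_1:\mathbb Q]$ of the pseudo-deformation ring of $1+\bar\chi$ with determinant $\chi$ is pro-modular and has exactly that dimension.*

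Zhang later obtained density and dimension theorems over $\mathbb Q$ [Zha25]. Thorne [Tho26] and Dotto–Thorne [DT] have proved residually reducible modularity results over general totally real fields. All of these concern rank two.

In higher rank, Chenevier [Che11], Hellmann–Margerin–Schraen [HMS] and Hernandez–Schraen [HS] showed that automorphic points fill certain components. Allen [All19] reaches every component when the residual representation is automorphic, has adequate image and satisfies conditions at $p$. The residually reducible lifting theorems of [Tho15] and [ANT] concern ordinary representations with a Steinberg place and distinct conjugate self-dual residual constituents.

### Main results and applications

Let $K$ be totally real, $F/K$ a CM quadratic extension with character $\delta$, and $c$ a complex conjugation. A *polarized representation* of rank $n$ is a pair $r=(\rho,B)$. Here $\rho:G_F\to\mathrm{GL}_n(A)$ is continuous and $B$ is a perfect **symmetric** pairing with
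$$B(\rho(g)x,\rho(cgc)y)=\epsilon^{1-n}(g)B(x,y).$$
The symmetry is the oddness condition. Equivalently, $r$ is a homomorphism from $G_K$ to the group $\mathcal G_n$ of [CHT, §2.1] with multiplier $\epsilon^{1-n}\delta^n$.

Let $\bar r=(\bar\rho,\bar B)$ be polarized over a finite field $k$ and unramified outside a finite set $S$ containing the places above $p$. We consider three rings, each with ramification restricted to $S$:

- $R$, the universal lifting ring of $\bar r$;
- $P$, the universal ring of determinants $D$ of $G_F$ lifting that of $\bar\rho$, with $D^c=D^\vee\epsilon^{1-n}$;
- $\mathbb T$, the big Hecke algebra of a definite unitary group, localized at $\bar\rho$ (see §4.1).

There are natural maps $R\leftarrow P\twoheadrightarrow\mathbb T$. A prime of $P$ or $R$ is *pro-modular* if it contains the image of $\ker(P\to\mathbb T)$.

**Theorem 1.0.2.** *Let $p$ be odd, $n\ge2$ and $F\not\subset K(\zeta_p)$. Let $\bar r$ be any polarized representation of rank $n$ over $k$, unramified outside $S$. There is a finite totally real extension $K'/K$ such that the following hold for the rings formed over $FK'/K'$ with the places above $S$. Put $d=[K':\mathbb Q]$.*

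1. *$R$ is a reduced, $\mathcal O$-flat local complete intersection of dimension $1+n^2+d\,n(n+1)/2$.*
2. *Every minimal prime of $R$ contracts to a minimal prime of $P$. The corresponding component has dimension $1+d\,n(n+1)/2$, and cuspidal automorphic points are Zariski dense in it.*
3. *The map $P\to R$ factors through $\mathbb T$. In particular, every prime of $R$ is pro-modular.*

The representation $\bar\rho$ may be a sum of characters, may have repeated constituents and need not be semisimple. The prime $p$ may be smaller than $n$. If $\bar\rho$ is absolutely irreducible over $FK'$, then $R$ is a power series ring over $P$, and (3) gives $P\cong\mathbb T$ with no adequacy assumption.

**Corollary 1.0.3** (Potential pro-modularity). *Let $p$ be odd and $F\not\subset K(\zeta_p)$. Each of the following representations of $G_F$ becomes pro-modular after a finite totally real base change.*

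1. *Any finitely ramified polarized representation over $\overline{\mathbb Q}_p$ of rank at least two.*
2. *$H^1(A_{\overline K},\mathbb Q_p)(1-g)$, for any abelian variety $A/K$ of dimension $g\ge1$.*
3. *$\sigma\oplus\sigma^{c\vee}\epsilon^{1-2m}$, for any continuous finitely ramified $\sigma:G_F\to\mathrm{GL}_m(\overline{\mathbb Q}_p)$.*

*Proof.* In (1), choose an integral model by [CHT, Lemma 2.1.5] and apply the theorem to its reduction. In (2), the pairing $\langle x,cy\rangle$ obtained from a Weil pairing is a polarization. In (3), the hyperbolic symmetric pairing is one. ∎

**Remark 1.0.4.** The extension $K'/K$ need not be soluble, and we do not prove pro-modularity over $K$ itself. Part (2) of the corollary concerns $p$-adic automorphic forms and makes no claim of classicality.

### The obstruction to the rank two method and the proof strategy

The method of Skinner–Wiles, Pan and Zhang finds a one-dimensional *nice prime* on a component and patches there. Two of its inputs are unavailable in our setting. It uses Washington's theorem to bound class groups, which requires an abelian splitting field. It also uses the $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$ to leave the ordinary locus. There is a further difficulty in higher rank: reducible ordinary families can be as large as irreducible ones.

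Our first new ingredient is to rigidify $\bar r$ by a flag at each $p$-adic place. The flags are chosen in general position with respect to one another and to all complex conjugations. A lifting that preserves such flags and has generic weights has Zariski dense image, however small the image of $\bar r$ is (Proposition 3.2.3).

The second is Theorem 3.1.1. It produces totally real $p$-extensions over which the Selmer group defined by the flags has dimension $o(d)$. The ordinary lifting space then has codimension $o(d)$ in a regular space. Serre's intersection inequality therefore forces *every* component of $R$ to meet one fixed Hida family in a large set. The Hida family comes from the Dwork family, after induction to rank $2n$ as in [BLGGT]. Patching at a point of the intersection puts an automorphic point on the component, and the infinite fern finishes the proof.

Several techniques are borrowed. Lowering Selmer ranks by twisting at chosen primes goes back to Mazur–Rubin [MR]. Dotto–Thorne [DT] avoid Washington's theorem in rank two by a different use of tame primes. The patching in §4.2 adapts [Tho15], [Pan] and [NT23], together with Taylor's Ihara avoidance [Tay]. The argument in §4.3 is a version of [HS], with the tangent space bound of [Ber]. We give proofs of the last two because the published hypotheses do not cover our situation.

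### Organization and audience

We assume familiarity with Galois deformations and Hida theory on definite unitary groups. Section 2 compares liftings with pseudo-representations. Section 3 contains the two new ingredients and uses no automorphic forms. Section 4 proves Theorem 1.0.2.

### 1.1. Notations and conventions

Let $E/\mathbb Q_p$ be finite, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. We enlarge $E$ freely; the assertions of Theorem 1.0.2 descend along such extensions. We write $\epsilon$ for the cyclotomic character. Artin maps, Hodge–Tate weights and ordinary representations are normalized as in [Tho12]. *Automorphic* means attached to a regular algebraic, conjugate self-dual, cuspidal representation of a general linear group.

Put $d=[K:\mathbb Q]$ and $d_v=[K_v:\mathbb Q_p]$. Let $S_p$ be the set of $p$-adic places, $h=|S_p|$ and $S^p=S\setminus S_p$. We write $G_v$ for a chosen decomposition group and $q_v$ for the size of the residue field. The dimension of a prime is that of its quotient ring.

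Each complex conjugation $c'$ gives a symmetric form $B_{c'}(x,y)=B(x,\rho(cc')y)$. It acts on $\operatorname{ad}r=\mathfrak{gl}_n$ as minus the adjoint for this form.

Cohomology with coefficients over $k((t))$ is continuous cohomology. The corresponding groups modulo $t^m$ have length $m\cdot\dim+O(1)$. Local duality, the Euler characteristic formulas and the Greenberg–Wiles formula therefore apply to it.

## 2. Pseudo-representations

### 2.1. Liftings and determinants

**Definition 2.1.1.** The datum $(F/K,S,\bar r)$ is *standard* if:

- $4\mid d$, $\zeta_p\notin F$, and $F/K$ is unramified at all finite places;
- each $v\in S$ splits in $F$, and $\bar\rho$ is trivial on $G_v$;
- for each $v\in S$, the field $K_v$ contains a root of unity of $p$-power order at least $n$.

Fix a standard datum and a full flag $\overline{\mathrm{Fil}}_v$ in $k^n$ for each $v\mid p$. Let $R^{\rm ord}$ classify liftings of $\bar r$ together with $G_v$-stable flags $\mathrm{Fil}_v$ lifting these. Let $\psi_{v,i}$ be the character on the $i$-th graded piece. These characters make $R^{\rm ord}$ an algebra over
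$$\Lambda=\mathcal O\Big[\Big[\prod_{v\mid p}\mathcal O_{K_v}^\times(p)^n\Big]\Big],\qquad \dim\Lambda=1+nd.$$

Let $P^{\rm ord}$ classify a determinant as in $P$ together with residually trivial characters $\psi_{v,i}$ of $G_v$. We require that each $g\in G_v$ have characteristic polynomial $\prod_i(X-\psi_{v,i}(g))$, and that
$$\operatorname{tr}\big(\gamma\,(g_1-\psi_{v,1}(g_1))\cdots(g_n-\psi_{v,n}(g_n))\big)=0\qquad(\gamma\in G_F,\ g_i\in G_v).\tag{2.1}$$
These identities are modelled on [ACC+, §6.2]. There is a natural map $P^{\rm ord}\to R^{\rm ord}$.

A point is *distinguished* if for each $v\mid p$ there is $g_v\in G_v$ such that the $\psi_{v,i}(g_v)$ are distinct there. This holds if the ratios $\psi_{v,i}/\psi_{v,j}$, $i\neq j$, have infinite order, since their kernels are then nowhere dense.

**Lemma 2.1.2.** *Let $\rho$ be a representation over a local ring satisfying the identities above. Suppose it is absolutely irreducible and distinguished at the closed point. Then there is a unique $G_v$-stable flag with graded characters $\psi_{v,1},\dots,\psi_{v,n}$.*

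*Proof.* The only candidate for $\mathrm{Fil}^i$ is the sum of the first $i$ eigenlines of $g_v$. The image of $\rho$ spans the matrix algebra, so the product in (2.1) is zero. Take $g_i=g$ and $g_j=g_v$ for $j\ne i$. This gives $(\rho(g)-\psi_{v,i}(g))\mathrm{Fil}^i\subset\mathrm{Fil}^{i-1}$. ∎

**Proposition 2.1.3.** *Let $(A,A')$ be $(P,R)$ or $(P^{\rm ord},R^{\rm ord})$. Let $\mathfrak q$ be a prime of $A'$ at which $\rho$ is absolutely irreducible, and distinguished in the second case. Let $\mathfrak q_0$ be its contraction. Then $A_{\mathfrak q_0}\to A'_{\mathfrak q}$ is flat, and its closed fibre is regular of dimension*
$$n^2+\dim A/\mathfrak q_0-\dim A'/\mathfrak q.$$

*Proof.* The Cayley–Hamilton algebra $\mathcal E$ of the universal determinant is finite over $A$, and the map $G_F\to\mathcal E$ is continuous [WE, Proposition 3.6]. Let $X$ be the $A$-scheme of finite type classifying representations $\mathcal E\to M_n$ with the given determinant, together with a polarization. In the second case, include stable flags with characters $\psi_{v,i}$. Comparing Artinian points shows that $A'$ is the completed local ring of $X$ at a $k$-point.

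Over the absolutely irreducible locus, $\mathcal E$ is Azumaya [Che14, Corollary 2.23]. There the representations form a $\mathrm{PGL}_n$-torsor. By Skolem–Noether, the invariant perfect pairings form a $\mathbb G_m$-torsor. Each is symmetric or alternating, and the sign is locally constant. At distinguished points the flags exist uniquely by Lemma 2.1.2. So $X$ is smooth of relative dimension $n^2$ over $A$ at the image of $\mathfrak q$. Since $X$ is excellent, flatness and regularity of the fibre follow.

Let $\mathfrak q_1\subset\mathfrak q$ be minimal over $\mathfrak q_0A'$. Its image is a generic point of $X_{\mathfrak q_0}$. By the dimension formula, the closure of this point has local dimension $n^2+\dim A/\mathfrak q_0$ at our $k$-point. Its completion is equidimensional, so this number is $\dim A'/\mathfrak q_1$. Catenarity gives the result. ∎

The same proof applies to a finitely generated profinite group in place of the Galois group, once it is equipped with a subgroup of index two, an involution $c$ and maps from the $G_v$.

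## 3. Galois deformation theory

### 3.1. Selmer groups in $p$-extensions

Let $K$ be totally real, with cyclotomic $\mathbb Z_p$-extension $K_\infty=\bigcup K_j$. Let $V$ be a finite $\mathbb F_p[G_K]$-module unramified outside $p$, and let $L$ be the splitting field of $V\oplus\mu_p$. Assume that each $v\mid p$ splits completely in $L$ and has only one place above it in $K_\infty$. Suppose we are given subspaces $V_v\subset V$ for $v\mid p$ such that
$$V_v\cap V^{c'=-1}=0\quad\text{for every complex conjugation }c'.\tag{3.1}$$
For a submodule $W\subset V$, put $W_v=W\cap V_v$ and
$$\operatorname{Sel}_S(K,W)=\ker\Big(H^1(G_{K,S},W)\to\bigoplus_{v\mid p}H^1(G_v,W/W_v)\Big).$$
We omit $S$ when $S=S_p$.

Call $K'/K$ *admissible* if it is a tower of cyclic extensions of degree $p$ and each $v\mid p$ has only one place above it in $K'_\infty$. Then $K'$ is totally real, is linearly disjoint from $L$, and satisfies the same assumptions as $K$.

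**Theorem 3.1.1.** *For every finite $S\supset S_p$ and every $\eta>0$ there is an admissible $K'/K$ such that, with $S'$ the set of places above $S$,*
$$\dim\operatorname{Sel}_{S'}(K',V)+|S'|\le\eta\,[K':\mathbb Q].$$

Let $\Omega=\mathbb F_p[[T]]$ and $\mathcal K=\mathbb F_p((T))$, with a generator of $\operatorname{Gal}(K_\infty/K)$ acting by $1+T$. Using the local conditions $W_v\otimes\mathcal K$, put
$$m(K,W)=\dim_{\mathcal K}\operatorname{Sel}(K,W\otimes\mathcal K).$$
Shapiro's lemma gives
$$\dim\operatorname{Sel}(K_j,W)=p^jm(K,W)+O(1)\qquad(j\to\infty).\tag{3.2}$$
In particular $m(K_j,W)=p^jm(K,W)$. Below, $C$ denotes constants depending only on $|V|$, $[L:K]$ and $h$. They are unchanged in admissible extensions.

**Proposition 3.1.2.** *Let $W\ne0$ be a submodule. Put $m=m(K,W)$ and $s'=\max_{W'\subsetneq W}\dim\operatorname{Sel}(K,W')$. There is an admissible $K'/K$ of degree $p$ such that $m(K',W')\le p\,m(K,W')$ for all $W'\subset V$, and*
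$$m(K',W)\le pm-\frac{m-s'}{\dim W}+C.$$

*Proof.* *Step I: two spaces of classes.* Let $\mathcal S=\operatorname{Sel}(K,W\otimes\Omega)$. Let $\Omega^\iota$ be $\Omega$ with the inverse action. Let $\mathcal S^*\subset H^1(G_{K,S_p},W^*(1)\otimes\Omega^\iota)$ consist of the classes that come from $(W/W_v)^*(1)\otimes\Omega^\iota$ at each $v\mid p$. The Greenberg–Wiles formula gives
$$\operatorname{rk}\mathcal S-\operatorname{rk}\mathcal S^*=\sum_{v\mid p}d_v\dim W_v-\sum_{v\mid\infty}\dim W^{c_v}.$$
This is at most $0$ by (3.1).

Let $\mathcal A\subset\operatorname{Sel}(K,W)$ and $\mathcal B\subset H^1(G_{K,S_p},W^*(1))$ be the images of $\mathcal S$ and $\mathcal S^*$ modulo $T$. The kernel of $\mathcal S/T\mathcal S\to\mathcal A$ is a subquotient of $\bigoplus_{v\mid p}H^1(G_v,W/W_v\otimes\Omega)[T]$, which has dimension at most $h\dim W$. The same argument applies to $\mathcal S^*$. Hence $\dim\mathcal A,\dim\mathcal B\ge m-C$.

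*Step II: a pairing of large rank.* Fix an isomorphism of groups $\mu_p\cong\mathbb F_p$. Let $\theta_0:G_K\to\mathbb F_p$ cut out $K_1$ and send the chosen generator to $1$. Classes in $\mathcal A$ and $\mathcal B$ restrict to homomorphisms on $G_L$.

Let $\mathcal A'\subset\mathcal A$ and $\mathcal B'\subset\mathcal B$ be subspaces with $\dim\mathcal A'>s'+C$ and $\dim\mathcal B'>C$. We claim that there are $a\in\mathcal A'$, $b\in\mathcal B'$ and $\varphi\in G_L$ with
$$\theta_0(\varphi)=1,\qquad\langle a(\varphi),b(\varphi)\rangle\ne0.$$

If $a(G_L)\subset W'\subsetneq W$, then the image of $a$ in $H^1(K,W/W')$ is inflated from $\operatorname{Gal}(L/K)$. If that image is zero, then $a$ comes from $\operatorname{Sel}(K,W')$, because the groups $G_v$ act trivially on $W$. So for each $W'$ these classes form a space of dimension at most $s'+C$. There are boundedly many $W'$. After increasing $C$, some $a\in\mathcal A'$ therefore has $a(G_L)=W$.

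Suppose $\varphi\mapsto\langle a(\varphi),b(\varphi)\rangle$ vanishes on $G_L$. Comparing its values at $\varphi$ and $\varphi\varphi'$, with $a(\varphi')=0$, shows that $b$ vanishes on $\ker(a|_{G_L})$. Such classes $b$ are inflated from a fixed group of bounded order. So for some $b\in\mathcal B'$ this quadratic form is non-zero. Since $p\ge3$ and $\theta_0|_{G_L}\ne0$, it is non-zero somewhere on the affine hyperplane $\theta_0=1$. This proves the claim.

Apply the claim repeatedly. At stage $i$, use the subspaces of classes vanishing at $\varphi_1,\dots,\varphi_{i-1}$. We obtain triples $(a_i,b_i,\varphi_i)$ for $1\le i\le\ell$, where $\ell\ge(m-s')/\dim W-C$. Consider
$$\beta(a,b)=\sum_i\lambda_i\langle a(\varphi_i),b(\varphi_i)\rangle,\qquad\lambda_i\in\{0,1\}.$$
The determinant of $(\beta(a_j,b_{j'}))_{j,j'\ge i}$ depends only on $\lambda_i,\dots,\lambda_\ell$. It is affine in $\lambda_i$, and its slope is a non-zero multiple of the next determinant. Choosing $\lambda_\ell,\dots,\lambda_1$ in turn, we arrange $\operatorname{rk}\beta\ge\ell$.

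*Step III: the extension.* For each $i$ with $\lambda_i=1$, choose a new place $w_i\nmid p$ whose Frobenius agrees with $\varphi_i$ on the finite extension cut out by $L$, $\theta_0$, $\mathcal A$ and $\mathcal B$. Choose a ramified $\theta_{w_i}\in H^1(G_{w_i},\mathbb F_p)$ such that $\operatorname{inv}(\theta_{w_i}\cup y)=y(\mathrm{Frob}_{w_i})$ for all unramified $y\in H^1(G_{w_i},\mu_p)$. For $v\mid p$, choose $\theta_v\in H^1(G_v,\mathbb F_p)$ that is not a multiple of $\theta_0$.

We want a global character $\theta$ equal to $\theta_v$ at $v\mid p$, and equal to $\theta_{w_i}$ modulo unramified classes. By Poitou–Tate duality, the obstruction is a functional on $H^1(G_{K,S_p},\mu_p)$. Every such functional is evaluation at the Frobenius of some further place $w_0$ split in $K(\mu_p)$. So $\theta$ exists and is unramified outside $\Sigma=S_p\cup\{w_0\}\cup\{w_i\}$. The field $K'$ that it cuts out is admissible, by the choice of the $\theta_v$.

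Let $G_K$ act on $\mathbb F_p[U]/U^p$ by $(1+U)^\theta$. Shapiro's lemma embeds $\operatorname{Sel}(K',W\otimes\mathcal K)$ in $\operatorname{Sel}_\Sigma(K,W\otimes\mathcal K[U]/U^p)$. We have $H^1(G_w,W\otimes\mathcal K)=0$ for $w\nmid p$, so $\operatorname{Sel}_\Sigma(K,W\otimes\mathcal K)$ still has dimension $m$. The local invariants at $p$ vanish, so $\operatorname{Sel}_\Sigma$ is left exact on the $U$-adic filtration. Hence
$$m(K',W)\le(p-1)m+m_1,\tag{3.3}$$
where $m_1\le m$ is the dimension of the space of classes that lift to $\operatorname{Sel}_\Sigma(K,W\otimes\mathcal K[U]/U^2)$. The same argument gives the inequality for every $W'$.

*Step IV: reciprocity.* Let $\mathcal S_1\subset\mathcal S$ be the preimage of the space of liftable classes, so that $\mathcal S/\mathcal S_1$ is free of rank $m-m_1$. Let $a\in\mathcal S_1$, with reduction $\bar a$. For some $j\ge1$ there is an integral Selmer cocycle $\tilde a=T^ja+Ua'$ with values in $W\otimes\Omega[U]/U^2$. Then $a'$ is a cocycle modulo $T^j$.

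At $w_i$, let $u$ generate tame inertia and let $\varphi$ be a Frobenius lift with $\theta(\varphi)=0$. We have $\tilde a(u^p)=(u-1)^{p-1}\tilde a(u)=0$ and $q_{w_i}\equiv1\pmod p$. The tame relation therefore gives $(\varphi-1)\tilde a(u)=(u-1)\tilde a(\varphi)$. Since $\varphi-1\equiv T\pmod{T^2}$, we obtain
$$a'(u)\equiv T^{j-1}\theta(u)\,\bar a(\varphi_i)\pmod{T^j}.$$
So for $b\in\mathcal S^*$, the invariant of $a'\cup b$ at $w_i$ is $T^{j-1}\langle\bar a(\varphi_i),\bar b(\varphi_i)\rangle$ in $\Omega/T^j$.

At $v\mid p$, the image of $a'$ in $H^1(G_v,W/W_v\otimes\Omega/T^j)$ lies in the image of the connecting map for the $U$-adic filtration. That image is $T^{j-1}\theta\otimes W/W_v$. So the invariant at $v$ vanishes if $\theta\cup\bar b=0$ in $H^2(G_v,W^*(1))$. The invariant at $w_0$ vanishes if $b|_{G_{w_0}}=0$.

These conditions on $b$ define the kernel of a map from $\mathcal S^*$ to an $\Omega$-module with at most $C$ generators. By reciprocity, $\beta$ thus vanishes on the product of a subspace of $\mathcal A$ of codimension at most $m-m_1$ and a subspace of $\mathcal B$ of codimension at most $C$. Hence $\ell\le m-m_1+C$. Together with (3.3), this proves the proposition. ∎

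*Proof of Theorem 3.1.1.* Put $\bar m(W)=m(K,W)/[K:\mathbb Q]$, and suppose $\bar m(V)>\eta/2$. Then some submodule $W$ satisfies
$$\bar m(W)-\max_{W'\subsetneq W}\bar m(W')>\frac{\eta}{2\dim V}.$$
Replace $K$ by $K_j$ with $j$ large, which does not change $\bar m$, and apply Proposition 3.1.2. By (3.2), the sum of $\bar m$ over all submodules of $V$ decreases by at least $\eta/(4p(\dim V)^2)$. This can happen only finitely often, so we reach a field with $\bar m(V)\le\eta/2$.

In the cyclotomic tower of this field, the number of places above $S$ is bounded. Each of them adds at most $\dim V$ to the dimension of the Selmer group. By (3.2), a high layer has the required property. ∎

### 3.2. Generic primes of the ordinary lifting ring

We return to a standard datum. Let $\mathfrak n_v\subset\operatorname{ad}\bar r$ be the nilradical of the stabilizer of $\overline{\mathrm{Fil}}_v$.

**Definition 3.2.1.** A flag is *transverse* if each of its steps is non-degenerate for every form $\bar B_{c'}$. The flags $\overline{\mathrm{Fil}}_v$ are *well placed* if they are all transverse, and there is a set of more than $n(n-1)$ places for which any $n$ of the lines $\overline{\mathrm{Fil}}{}^1_v$ span $k^n$.

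A self-adjoint operator preserving a transverse flag also preserves the orthogonal flag, so it is diagonalizable. Thus transversality implies (3.1) for $V_v=\mathfrak n_v$.

Well placed flags remain so over any totally real extension. Indeed, the new decomposition groups can be taken inside $G_F$-conjugates of the old ones, and we translate the flags accordingly. Above each old place, one flag can be left unchanged.

Let $s$ be an upper bound for $|S|$, for $\dim_kH^1(G_{K,S},k)$, and for $\dim_k\operatorname{Sel}_S(K,\operatorname{ad}\bar r)$ with local conditions $\mathfrak n_v$. The constants in $O(s)$ depend only on $n$. For $v\mid p$, choose a torsion-free closed subgroup $J_v\subset\mathcal O_{K_v}^\times(p)$ of rank at least $d_v-s$ with trivial image in $G_{K,S}^{\rm ab}$.

A one-dimensional prime $\mathfrak p\ni\varpi$ of $R^{\rm ord}$ is *generic* if, for every $v\mid p$, the restrictions of $\psi_{v,1},\dots,\psi_{v,n}$ to $J_v$ are multiplicatively independent modulo $\mathfrak p$.

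**Proposition 3.2.2.** *The ring $R^{\rm ord}$ is a quotient of a power series ring over $\mathcal O$ in $nd+O(s)$ variables. Moreover, there is a constant $C_n$ such that every closed subset of $\operatorname{Spec}R^{\rm ord}/\varpi$ of dimension greater than $nd-\min_vd_v+C_ns$ contains a generic prime.*

*Proof.* Consider a tangent vector of $R^{\rm ord}/\varpi$ along which all $\psi_{v,i}$ are trivial. It consists of a cocycle taking each $G_v$ into $\mathfrak n_v$, together with deformations of the flags. Such vectors form a space of dimension at most $s+n^2+hn^2$. The first-order deformations of the $\psi_{v,i}$ form a space of dimension $n(d+2h)$, in which the unramified ones have dimension $nh$. This proves the first assertion, and it shows that $\dim R^{\rm ord}/\mathfrak m_\Lambda=O(s)$.

For $0\ne(a_i)\in\mathbb Z^n$, the locus in $\operatorname{Spec}\Lambda/\varpi$ where $\prod_i\psi_{v,i}^{a_i}$ is trivial on $J_v$ has dimension at most $nd-d_v+s$. Its preimage has dimension at most $nd-d_v+O(s)$. In a complete local ring of positive dimension, countably many closed subsets of smaller dimension are avoided by some one-dimensional prime [Tho15, Lemma 1.9]. ∎

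**Proposition 3.2.3.** *Suppose that the flags are well placed and $\mathfrak p$ is generic. For every finite $F'/F$, the group $\rho_{\mathfrak p}(G_{F'(\zeta_{p^\infty})})$ is Zariski dense in $\mathrm{GL}_n$.*

*Proof.* Work over an algebraic closure of the residue field of $\mathfrak p$. The $\psi_{v,i}$ are distinct, so $\rho_{\mathfrak p}$ is multiplicity free. Let $\sigma$ be an irreducible subrepresentation. By the polarization, $\sigma'=\sigma^{c\vee}\epsilon^{1-n}$ is a quotient.

The character $\det\sigma/\det\sigma'$ is $\det\sigma\cdot\det\sigma^c$ times a power of $\epsilon$. It extends to $G_{K,S}$, so it is trivial on $J_v$. By genericity, the same $\psi_{v,i}$ occur in $\sigma$ and $\sigma'$. Hence $\sigma\cong\sigma'$, and $\sigma$ is a direct summand. It follows that $\rho_{\mathfrak p}$ is semisimple.

Let $H^0$ be the identity component of the Zariski closure of its image; this group is reductive. The closure of $\rho_{\mathfrak p}(G_v)$ surjects onto the diagonal torus. So $H^0$ contains a maximal torus of $\mathrm{GL}_n$ stabilizing $\mathrm{Fil}_v$. The irreducible $H^0$-summands are therefore pairwise non-isomorphic, and each line $\mathrm{Fil}_v^1$ lies in one of them.

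There are at most $n$ summands. One of them contains $n$ lines whose reductions are independent, so it is the whole space. A connected reductive subgroup of $\mathrm{GL}_n$ of maximal rank is a Levi subgroup. Being irreducible, $H^0$ equals $\mathrm{GL}_n$.

The closure in the statement now contains $\mathrm{SL}_n$, by taking commutators. Its determinant is infinite, because $\epsilon$ is trivial on $J_v$ while $\prod_i\psi_{v,i}$ has infinite order there. ∎

**Proposition 3.2.4.** *Let $\mathfrak c$ be a minimal prime of $R$.*

1. *We have $\dim R/\mathfrak c\ge1+n^2+d\,n(n+1)/2$ and $\dim R^{\rm ord}/\mathfrak cR^{\rm ord}\ge nd-O(s)$.*
2. *If $\mathfrak p\supset\mathfrak cR^{\rm ord}$ is generic, there is a prime $\mathfrak q$ with $\mathfrak cR^{\rm ord}\subset\mathfrak q\subset\mathfrak p$ and $\dim R^{\rm ord}/\mathfrak q\ge1+n^2+nd$.*

*Proof.* Obstruction theory and the global Euler characteristic formula give
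$$R\cong\mathcal O[[x_1,\dots,x_a]]/(f_1,\dots,f_b),\qquad a-b=n^2+d\,n(n+1)/2.\tag{3.4}$$
Put $n_0=n(n-1)/2$. Liftings with arbitrary lifts of the flags are classified by a power series ring $R^\flat$ over $R$ in $hn_0$ variables. The maximal pro-$p$ quotient of $G_v$ has $d_v+2$ generators. So the ideal $I_v\subset R^\flat$ expressing the stability of $\mathrm{Fil}_v$ has $(d_v+2)n_0$ generators. This proves (1).

For (2), by Krull's theorem it suffices to show that $I_v$ has $(d_v+1)n_0$ generators locally at $\mathfrak p$. Let $\kappa$ be the residue field of $\mathfrak p$. Choose a basis adapted to the universal flag, and let $\mathfrak b$ be the algebra of upper triangular matrices. Then $I_v$ is generated by the entries of the $\rho(g)$ below the diagonal.

Applying an $R^\flat$-linear map $I_v\to\kappa$ to these entries gives a continuous function $z:G_v\to\mathfrak{gl}_n/\mathfrak b$. It satisfies $z(gg')=z(g)\rho_{\mathfrak p}(g')+\rho_{\mathfrak p}(g)z(g')$. Thus $\operatorname{Hom}(I_v,\kappa)$ embeds in $Z^1(G_v,\mathfrak{gl}_n/\mathfrak b)$. The characters of $\mathfrak{gl}_n/\mathfrak b$ have infinite order, so its $H^2$ vanishes. The local Euler characteristic formula now gives $\dim Z^1=(d_v+1)n_0$. ∎

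## 4. Pro-modularity

### 4.1. Hecke algebras

For a standard datum there is a unitary group of rank $n$ for $F/K$ that is compact at infinity and quasi-split at every finite place. We use hyperspecial level outside $S$ unless stated otherwise.

To define $\mathbb T$, take the principal congruence subgroup modulo $v$ at each $v\in S^p$. Form the inverse limit, over levels at $p$, of the algebras generated by the Hecke operators at split places outside $S$, and localize at $\bar\rho$. An automorphic lift of $\bar\rho^{\rm ss}$ unramified outside $S$ is tame at $S^p$. By descent [Lab], it gives a point of $\mathbb T$.

We also need ordinary forms. For $v\in S^p$, let $\chi_v$ be an $n$-tuple of characters of $k(v)^\times$ of $p$-power order, viewed as a character of the Iwahori subgroup. Let $Q$ be a finite set of split places outside $S$ with $q_w\equiv1\pmod{p^N}$. Let $\Delta_Q=(\mathbb Z/p^N)^{n|Q|}$ be the corresponding quotient of the product of their Iwahori subgroups.

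Let $M_Q^\chi$ be the Pontryagin dual of Hida's space of ordinary $E/\mathcal O$-valued forms with character $\chi$ at $S^p$ and level $\ker(\prod\mathrm{Iw}_w\to\Delta_Q)$ at $Q$, localized at $\bar\rho$. We sometimes add Iwahori level at one auxiliary split place $v_a$. The following facts come from [Ger, §2], [Tho12, §§6, 8], [Tho15, §4] and [Lab].

**(H1)** The module $M_\emptyset^\chi$ is finite free over the Iwasawa algebra of an open subgroup of the group defining $\Lambda$. If $v_a$ is present and $q_{v_a}\not\equiv1\pmod p$, all stabilizers have order prime to $p$. In that case $M_Q^\chi$ is finite free over $\Lambda[\Delta_Q]$, its $\Delta_Q$-coinvariants are the module of Iwahori level at $Q$, and $M_Q^\chi/\varpi$ is independent of $\chi$.

**(H2)** The ring $P^{\rm ord}$, with ramification also allowed at $Q$ and $v_a$, surjects onto the Hecke algebra of $M_Q^\chi$. The characteristic polynomials of inertia are given by $\chi_v$ at $v\in S^p$ and by the diamond operators at $Q$. At Iwahori level, the centre of the Iwahori–Hecke algebra acts through the characteristic polynomial of Frobenius. These identities, and those defining $P^{\rm ord}$, hold because they hold at a dense set of classical points.

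**(H3)** Let $\mathbb T^{\rm ord}$ be the Hecke algebra of $M^1_\emptyset$. Its points of locally algebraic dominant weight are classical and dense. Those with irreducible Galois representation are exactly the ordinary automorphic points having the prescribed level.

### 4.2. Patching at a nice prime

**Definition 4.2.1.** A one-dimensional prime $\mathfrak p\ni\varpi$ of $R^{\rm ord}$ is *nice* if it contains $\ker(P^{\rm ord}\to\mathbb T^{\rm ord})$ and the following hold.

1. On $H=G_{F(\zeta_{p^\infty})}$, the representation $\rho_{\mathfrak p}$ is absolutely irreducible, and the elements with distinct eigenvalues are dense.
2. For some $g\in G_F$, the value $\bar\epsilon(g)$ is not a quotient of two (possibly equal) eigenvalues of $\rho_{\mathfrak p}(g)$.
3. For $v\mid p$ and $i\ne j$, the character $\psi_{v,i}/\psi_{v,j}$ has infinite order on inertia.
4. $\rho_{\mathfrak p}$ is trivial on $G_v$ for $v\in S^p$.

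**Theorem 4.2.2.** *Let $\mathfrak p$ be nice and let $\mathfrak q\subset\mathfrak p$ be a prime. Suppose that, modulo $\mathfrak q$, inertia at $S^p$ is unipotent and the $\psi_{v,i}$ are trivial on the roots of unity of $K_v$. Then, after adding Iwahori level at one place $v_a$, the map $P^{\rm ord}\to R^{\rm ord}/\mathfrak q$ factors through $\mathbb T^{\rm ord}$.*

*Proof.* Enlarging $k$, assume that the normalization of $R^{\rm ord}/\mathfrak p$ is $\mathfrak o=k[[t]]$. Put $\kappa=k((t))$ and $\mathfrak g=\operatorname{ad}r_{\mathfrak p}$, a free $\mathfrak o$-module. By (2), choose a split place $v_a\notin S$ with $q_{v_a}\not\equiv1\pmod p$ and $H^2(G_{v_a},\mathfrak g_\kappa)=0$. From now on we allow arbitrary ramification, and use Iwahori level, at $v_a$.

We also replace every ring and module by its quotient on which the $\psi_{v,i}$ kill roots of unity. Thus $\Lambda$ becomes a power series ring over $\mathcal O$ in $nd$ variables. By Nakayama's lemma and (H1), the contraction of $\mathfrak p$ lies in the support of $M^\chi=M^\chi_\emptyset$ for every $\chi$. We use $\chi=1$, and one choice in which each tuple $\chi_v$ has distinct entries.

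*Step I: Taylor–Wiles places.* Define a Selmer group $\operatorname{Sel}$ for $\mathfrak g_\kappa$ as follows. Classes are trivial at $S^p$ and unrestricted at $v_a$. At $v\mid p$ they come from classes in $H^1(G_v,\mathfrak b_v)$ whose diagonal part kills roots of unity, where $\mathfrak b_v$ is the stabilizer of the flag.

By (3), $\mathfrak g_\kappa/\mathfrak b_v$ has no invariants and the nilradical of $\mathfrak b_v$ has no $H^2$. Hence $h^2(G_v,\mathfrak b_v)=n$, and the condition on roots of unity has codimension $n$. So the local condition has dimension $h^0(G_v,\mathfrak g_\kappa)+d_vn(n+1)/2$. Neither $\mathfrak g_\kappa$ nor $\mathfrak g_\kappa(1)$ has global invariants. Therefore
$$\dim\operatorname{Sel}-\dim\operatorname{Sel}^*=nd-n^2|S^p|.\tag{4.1}$$

Let $0\ne z\in\operatorname{Sel}^*$. Its restriction to $H$ is non-zero, because $\delta\bar\epsilon\ne1$ implies $H^1(F(\zeta_{p^\infty})/K,\kappa(\delta\bar\epsilon))=0$. Suppose $z(g)\in(g-1)\mathfrak g_\kappa$ for all $g\in H$ with distinct eigenvalues. Then $\operatorname{tr}(z(g)\rho_{\mathfrak p}(g))=0$ for those $g$, and by (1) for all $g\in H$. The first-order deformation of $\rho_{\mathfrak p}|_H$ defined by $z$ then has constant trace. By Carayol's lemma it is trivial, a contradiction.

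Hence there are $g_1,\dots,g_q\in H$ with distinct eigenvalues such that
$$\operatorname{Sel}^*\hookrightarrow\bigoplus_i\mathfrak g_\kappa/(g_i-1).\tag{4.2}$$
Choose sets $Q_N=\{w_{1,N},\dots,w_{q,N}\}$ of split places with norms congruent to $1$ modulo $p^N$, whose Frobenius elements converge to the $g_i$.

*Step II: the patched ring.* Let $L$ be the splitting field of $\bar r$ and $\bar\epsilon$. Let $\Gamma_N$ be the Galois group over $K$ of the maximal pro-$p$ extension of $L$ unramified outside $S\cup\{v_a\}\cup Q_N$, with $Q_0=\emptyset$. All our liftings and determinants factor through these groups.

Let $\Gamma$ be the profinite free product of $\langle c\rangle$, the $G_v$ for $v\in S$, and a free group on letters $\gamma_1,\dots,\gamma_b,u_1,\dots,u_q$. Send the $\gamma_i$ to fixed elements of $G_K$ generating $\Gamma_0$, and send $u_i$ to a generator of inertia at $w_{i,N}$. The resulting map $\Gamma\to\Gamma_N$ is surjective, as one checks modulo the Frattini subgroup of the subgroup fixing $L$. Its composite with $\Gamma_N\to\Gamma_0$ does not depend on $N$.

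Let $R_\Gamma$ and $P_\Gamma$ be the ordinary rings for $\Gamma$. We view $\mathfrak q\subset\mathfrak p$ as primes of $R_\Gamma$. Let $I_N\subset R_\Gamma$ cut out the liftings that factor through $\Gamma_N$. Fix a non-principal ultrafilter; "almost all $N$" refers to it. Let $I_\infty$ be the ideal of limits of sequences $x_N\in I_N$. For each $m$, the ideals $I_\infty$ and $I_N$ agree modulo $\mathfrak m^m$ for almost all $N$. We use the same notation for other sequences of ideals.

Let $\widehat R$ be the completed localization of $R_\Gamma[[t]]$ at the kernel of its map onto $\mathfrak o$. Let $R_{\rm loc}$ be the completed tensor product of the unrestricted local lifting rings at $S^p$. Let $\widehat R_{\rm loc}$ be the completed localization of $R_{\rm loc}[[t]]$ at the prime generated by $\mathfrak m_{\rm loc}$. By (4), there is a local map $\widehat R_{\rm loc}\to\widehat R$, and both rings have residue field $\kappa$. We claim that there is a surjection
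$$\widehat R_{\rm loc}[[x_1,\dots,x_e]]\twoheadrightarrow\widehat R/I_\infty,\qquad e=n^2+nd+nq-n^2|S^p|.\tag{4.3}$$

It suffices to bound by $em+O(1)$ the length of the module of $\mathcal O$-derivations $R_\Gamma\to\mathfrak o/t^m$ that kill $I_\infty$ and $\mathfrak m_{\rm loc}$. For fixed $m$, we may replace $I_\infty$ by $I_N$ for almost all $N$. A derivation then gives a cocycle in $\mathfrak g/t^m$ satisfying the conditions of Step I, with no condition at $Q_N$. By (3), the cocycle determines the deformation of the flags up to a group of bounded length.

Coboundaries contribute at most $n^2m$. For $N$ large in terms of $m$, each place of $Q_N$ adds $nm+O(1)$ to the Greenberg–Wiles formula. The dual Selmer group has length $O(1)$ by (4.2). These bounds depend only on $r_{\mathfrak p}$, its flags and the $g_i$. Now (4.1) proves the claim.

*Step III: the patched modules.* Let $\Delta_\infty=\mathbb Z_p^{nq}$, with generators $\delta_{ij}$. Let $S_\infty=\Lambda[[\Delta_\infty]]$, with augmentation ideal $\mathfrak a$. Write $M_N=M^\chi_{Q_N}$. Map $\Delta_\infty$ onto $\Delta_{Q_N}$ so that $u_i$ has characteristic polynomial $\prod_j(X-\delta_{ij})$ on $M_N$. The ranks of the $M_N$ may be unbounded, and we first deal with this.

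Let $\mathcal H$ be the Iwahori–Hecke algebra of $\mathrm{GL}_n$ over $\mathcal O[\mathbf q^{\pm1/2}]$. It is finite over its centre, the ring of symmetric Laurent polynomials. Let $\mathbf 1\in\mathcal H$ be the characteristic function of the maximal compact subgroup. Consider the point of the centre given by $\mathbf q^{1/2}=1$ and the eigenvalues of $\rho_{\mathfrak p}(g_i)$. These eigenvalues are distinct, so the geometric fibre of $\mathcal H$ there is the crossed product of $S_n$ with the functions on a free orbit. This is a matrix algebra in which $\mathbf 1\ne0$. By Nakayama's lemma, some central element of $\mathcal H\mathbf 1\mathcal H$ is non-zero at that point.

By (H2), the product over $i$ of these central elements acts on $M_N/\mathfrak a$ as an element $f_N\in P_\Gamma$. The limit $f$ of the $f_N$ is not in $\mathfrak p$. Since $\mathbf 1$ factors through spherical level, there are $P_\Gamma$-linear maps
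$$(M^\chi)^{\oplus l}\longrightarrow M_N/\mathfrak aM_N\twoheadrightarrow M^\chi,\tag{4.4}$$
where $l$ is independent of $N$ and $f_N$ kills the cokernel of the first map.

Let $A$ be the quotient of $P_\Gamma[[\Delta_\infty]][[y]]$ by the relations for the characteristic polynomials of the $u_i$. Then $A/y$ is finite over $P_\Gamma$. For almost all $N$, the ring $A$ acts on $M_N$, with $y$ acting as $f_N-f$. Let $J_N$ be the annihilator. Put $\mathfrak P=(\mathfrak p\cap P_\Gamma,\mathfrak a,y)$ and
$$\mathcal M_j=\varprojlim_m\ \prod\nolimits^{\rm ultra}_N M_N/(\mathfrak a^j+\mathfrak m_{S_\infty}^m)M_N .$$
By (H1) and [Stacks, Tag 0912], $\mathcal M_j$ is flat over $S_\infty/\mathfrak a^j$, and its formation commutes with quotients by ideals of $S_\infty$.

The maps (4.4) pass to the limit, and $f+y\notin\mathfrak P$. Hence $(\mathcal M_1)_{\mathfrak P}$ is a non-zero quotient of $(M^\chi)^{\oplus l}_{\mathfrak P}$. It follows that every $(\mathcal M_j)_{\mathfrak P}$ is finitely generated.

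For fixed $j$ and $m$, the image of $f_N$ on each $\mathfrak a$-adic graded piece of $M_N/(\mathfrak a^j+\mathfrak m^m_{S_\infty})$ has length bounded independently of $N$, by (4.4). So the image of $f_N^j$ on the whole module has bounded length. That image is killed by $J_N$ and by a fixed power of $\mathfrak m_A$. It is therefore killed by $J_\infty$ for almost all $N$. Hence $J_\infty$, which contains $y$, kills $(\mathcal M_j)_{\mathfrak P}$.

Put
$$\mathsf M^\chi=\varprojlim_j\widehat{A_{\mathfrak P}}\otimes_A\mathcal M_j .$$
This is a non-zero finite module over the completed localization $\widehat P$ of $P_\Gamma$ at $\mathfrak p\cap P_\Gamma$. It is flat over $S_\infty$ by the local criterion. The prime $\mathfrak P\cap S_\infty$ has dimension one by (3), so $\operatorname{depth}\mathsf M^\chi\ge nd+nq$.

By Proposition 2.1.3, $\widehat P\to\widehat R$ is flat with regular closed fibre of dimension $n^2+1$; the extra dimension comes from $t$. So $\mathsf N^\chi=\widehat R\otimes_{\widehat P}\mathsf M^\chi$ satisfies
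$$\operatorname{depth}\mathsf N^\chi\ge1+n^2+nd+nq.\tag{4.5}$$
Moreover, $\mathsf N^\chi/\varpi$ is independent of $\chi$.

We check that $I_\infty$ kills $\mathsf N^\chi$. Choose $h_1,\dots,h_{n^2}$ whose images under $\rho_{\mathfrak p}$ form a basis of $M_n(\kappa)$. Then $\mathfrak d=\det(\operatorname{tr}h_ih_j)$ is not in $\mathfrak p$. For $g\in\ker(\Gamma\to\Gamma_N)$, the entries of $\mathfrak d(\rho(g)-1)$ are $R_\Gamma$-linear combinations of the elements $\operatorname{tr}(gh_i)-\operatorname{tr}(h_i)$. These lie in the contraction of $J_N$ to $P_\Gamma$. In the limit, $\mathfrak dI_\infty$ lies in the ideal generated by the contraction of $J_\infty$, as required.

*Step IV: Ihara avoidance.* By (H2) and (4.3), $\mathsf N^\chi$ is a finite module over $R_\infty^\chi=\widehat R^\chi_{\rm loc}[[x_1,\dots,x_e]]$. Here the superscript imposes the characteristic polynomials of inertia given by $\chi$. For $\mathcal O$ large, [Tho12, Proposition 3.16] and [BLGHT, Lemma 3.3] give the following facts.

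- Both rings $R^\chi_{\rm loc}$ are equidimensional of dimension $1+n^2|S^p|$, with generic points of characteristic zero.
- For distinct characters, $\operatorname{Spec}R_{\rm loc}^\chi$ is irreducible.
- Every prime of $R^1_{\rm loc}$ minimal over $\varpi$ contains a unique minimal prime.

These facts pass to $R_\infty^\chi$, with the dimension increased by $e$. Indeed, after enlarging $k$, the quotient by each of the primes just mentioned has a normalization with residue field $k$. Adjoining power series variables, localizing and completing keeps this excellent ring normal and local. So these primes remain prime.

By (4.5), the depth of $\mathsf N^\chi$ equals $\dim R^\chi_\infty$. Its support is therefore a union of components. For distinct characters the support is everything. Reducing modulo $\varpi$, the support of $\mathsf N^1$ contains the special fibre of $R^1_\infty$. By the third fact, it is all of $\operatorname{Spec}R^1_\infty$.

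Lift $\mathfrak q$ to a prime of $\widehat R/I_\infty$ by faithful flatness. This prime lies in $\operatorname{Spec}R_\infty^1$, so $\mathsf M^1$ has a non-zero fibre at its contraction. Each $\delta_{ij}-1$ is nilpotent on that fibre, because $u_i$ is trivial in $\Gamma_0$. So $\mathsf M^1/\mathfrak a$ also has a non-zero fibre there. This module is a quotient of $\widehat P\otimes(M^1)^{\oplus l}$. Hence the contraction of $\mathfrak q$ lies in the support of $M^1$. ∎

### 4.3. The infinite fern

We first give a short proof of a lemma of [HMS] and [HS, §2]. Let $\mathcal D$ be an $n$-dimensional vector space with a decreasing flag $\mathcal H_i$, where $\mathcal H_i$ has codimension $i$. Let $\mathfrak b$ be the algebra of endomorphisms preserving it. For an increasing full flag $\mathcal F$, put
$$\mathfrak a(\mathcal F)=\{\nu\in\mathfrak b:\ \nu\mathcal F_i\subset\mathcal F_i\text{ and }\operatorname{tr}(\nu\mid\mathcal F_i)=\operatorname{tr}(\nu\mid\mathcal D/\mathcal H_i)\text{ for all }i\}.$$

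**Lemma 4.3.1.** *Let $e_1,\dots,e_n$ be a basis whose flag $\mathcal F$ is opposite to $\mathcal H$. For $a\le b$, let $\mathcal F^{ab}$ be the flag obtained by moving $e_b$ to position $a$. Then each $\mathfrak a(\mathcal F^{ab})$ has dimension $n$, and together they span $\mathfrak b$.*

*Proof.* Choose a basis adapted to both $\mathcal F^{ab}$ and $\mathcal H$, with $\mathcal H_i=\langle x_{i+1},\dots,x_n\rangle$. Since $\mathcal F_i^{ab}\supset\mathcal F_{i-1}$, we have $\mathcal F_i^{ab}=\langle x_1,\dots,x_{i-1},x_{m_i}\rangle$ for some $m_i\ge i$. The endomorphisms preserving both flags are spanned by the diagonal ones and the maps $x_i\mapsto x_{m_i}$ with $m_i>i$. For each such $i$, the trace condition equates the diagonal entries in positions $i$ and $m_i$. So the dimension is $n$.

We have $m_i=i$ for $i<a$. Hence the elementary map $x_a\mapsto x_{m_a}$ lies in $\mathfrak a(\mathcal F^{ab})$, even when $m_a=a$. It kills $\mathcal H_a$ and sends $\mathcal H_{a-1}$ onto the line spanned by the projection of $e_b$ to $\mathcal H_{a-1}$ along $\mathcal F_{a-1}$. As $b$ varies, these maps give a basis of $\operatorname{Hom}(\mathcal H_{a-1}/\mathcal H_a,\mathcal H_{a-1})$. These spaces are the graded pieces of $\mathfrak b$ for the filtration by annihilators of the $\mathcal H_a$. ∎

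Let $G_1$ be the intersection of the finitely many open subgroups of $G_{F,S}$ of index at most $n$.

**Definition 4.3.2.** A closed point $x$ of $\operatorname{Spec}P[1/p]$ is *good* if:

1. $\rho_x$ is automorphic and crystalline above $p$;
2. $\rho_x|_{G_1}$ is absolutely irreducible;
3. for each $v\mid p$, the products of the crystalline Frobenius eigenvalues over distinct subsets of equal size are distinct, and no two eigenvalues have ratio $q_v$;
4. for each $v\mid p$, some ordering of the eigenlines gives a flag opposite to the Hodge flag at every embedding $\tau:K_v\to E$.

Suppose (2) holds and the Hodge–Tate weights are regular. By Sen's theorem, the identity component of the Zariski closure of the image contains a regular semisimple element. Its irreducible summands are then distinct and at most $n$ in number, so $G_1$ preserves each of them. Thus the identity component acts irreducibly.

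**Proposition 4.3.3.** *If $x$ is good, then $P_x$ is regular of dimension $d\,n(n+1)/2$. Good points are dense in the component through $x$.*

*Proof.* By the preceding remark, $\rho_x(G_{F(\zeta_{p^\infty})})$ is enormous [NT23, §2.32]. Hence $H^1_f(K,\operatorname{ad}r_x)=0$ by [NT23, Theorem A]. At $v\in S^p$ every local class lies in $H^1_f$, by genericity [All16]. At $v\mid p$ we have $H^1_f=H^1_g$ by (3).

A first-order deformation of $\rho_x|_{G_v}$ is almost de Rham. Fontaine's operator on $D_{\rm pdR}$ gives, for each $\tau$, an element $\nu_\tau$ of the stabilizer $\mathfrak b_\tau$ of the Hodge flag [BHS, §3]. These elements all vanish exactly when the deformation is de Rham. Up to a fixed sign, $\nu_\tau$ acts on the graded pieces by the derivatives of the Sen weights. We obtain an injection
$$\nu:T_x\operatorname{Spec}P\hookrightarrow\bigoplus_{v,\tau}\mathfrak b_\tau,\tag{4.6}$$
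whose target has dimension $d\,n(n+1)/2$.

Let $Z$ be the reduced Zariski closure of the good points. We show that $T_xZ$ surjects onto this target for every good $x$. Each component of $Z$ contains a good point at which $Z$ is regular, so each component then has dimension $d\,n(n+1)/2$. Together with (4.6), this proves the proposition.

We use the eigenvariety $\mathscr E$ of our unitary group and tame level [NT21, §2]. It is reduced and equidimensional of dimension $nd$. Locally it is finite over an open subset of weight space, with each component surjecting. It carries a determinant and characters $\delta_{v,i}$ of $K_v^\times$. Every choice of orderings $(\alpha_{v,i})$ of the Frobenius eigenvalues of $x$ gives a point $z\in\mathscr E$. There $\delta_{v,i}=\operatorname{unr}(\alpha_{v,i})\prod_\tau\tau^{-k_{\tau,i}}$, where $k_{\tau,1}<\dots<k_{\tau,n}$ are the Hodge–Tate weights.

Near $z$, the slopes are constant and (2) holds. Consider the nearby points of algebraic weight whose gaps $k_{\tau,i+1}-k_{\tau,i}$ are large and grow rapidly with $i$. They are classical and unramified at $p$. They satisfy (3) by comparison of valuations, and (4) by weak admissibility. So good points are dense in a neighbourhood of $z$, and this neighbourhood maps to $Z$.

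Put $\Delta_i=\delta_{v,1}\cdots\delta_{v,i}$. Near $z$, the cohomology of $D_{\rm rig}(\wedge^i\rho|_{G_v})(\Delta_i^{-1})$ is computed by a perfect complex in degrees $0$ to $2$, compatibly with base change [KPX, §4.4]. By (3), its $H^0$ has dimension one at $z$ and at the nearby good points. In a complex minimal at $z$, the term of degree zero therefore has rank one. The first differential vanishes on a dense set, so it is zero.

Consequently, along any tangent vector at $z$, the rank one $(\varphi,\Gamma)$-module of $\Delta_i$ maps to $D_{\rm rig}(\wedge^i\rho)$, lifting the non-zero map at $z$. Apply $D_{\rm pdR}$, and let $\mathcal F_\tau$ be the flag of eigenlines defined by $z$. We find that $\nu_\tau$ preserves $\wedge^i\mathcal F_{\tau,i}$ and acts on it by the derivative of the weight of $\Delta_i$, with the same sign as before. The Sen weights on $\mathscr E$ are the weights of the $\delta_{v,i}$. Hence $\nu_\tau\in\mathfrak a(\mathcal F_\tau)$.

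Suppose the deformation of $\rho_x$ along this tangent vector is trivial. Then $\Delta_i$ has constant weight, so it is crystalline. Applying $D_{\rm cris}$ shows that its Frobenius eigenvalue is constant as well. The determinant and the $\delta_{v,i}$ generate the completed local ring of $\mathscr E$, so the tangent vector is zero. Thus
$$T_z\mathscr E\hookrightarrow\bigoplus_{v,\tau}\mathfrak a(\mathcal F_\tau).$$
For the orderings in Lemma 4.3.1, starting from those in (4), the target has dimension $nd$. The map is then an isomorphism. By the same lemma, these images span $\bigoplus\mathfrak b_\tau$. ∎

### 4.4. Automorphic lifts with prescribed flags

**Proposition 4.4.1.** *Let $\bar\sigma:G_K\to\mathrm{GSp}_{2n}(k)$ have multiplier $\bar\epsilon^{1-2n}$. Fix finitely many self-dual full flags in $k^{2n}$ and a finite extension of $K$. There are a totally real $K_1/K$, linearly disjoint from that extension, and a lift $\sigma_0:G_{K_1}\to\mathrm{GSp}_{2n}(\mathcal O)$ with multiplier $\epsilon^{1-2n}$, such that:*

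1. *$\sigma_0$ comes from an ordinary self-dual cuspidal representation of weight zero, and is irreducible on every open subgroup;*
2. *for suitable decomposition groups above $p$, every ordinary flag of $\sigma_0$ reduces to a $\bar\sigma(G_F)$-translate of a given flag, and every given flag occurs.*

*Proof.* We refine the local conditions in the proof of [BLGGT, Theorem 3.1.2], which allows any odd $p$ and any image. That proof constructs a smooth geometrically connected curve $\mathcal T$ over a totally real field. Its points are fibres $V_t$ of a symplectic local system from the Dwork family, with a symplectic isomorphism $V_t/\lambda\cong\bar\sigma$ and a level structure at an auxiliary prime $l'$. Here $\lambda\mid p$ is a prime of the coefficient field.

The proof shows that $V_t$ comes from a cuspidal representation at each totally real point satisfying a linear disjointness condition, an open condition above $l'$, and $v(t)<0$ for $v\mid p$. This cuspidal representation has weight zero. It is an unramified twist of Steinberg above $p$, and hence ordinary. By local–global compatibility [Car], $V_t$ has monodromy of rank $2n-1$ above $p$. So it is irreducible on every open subgroup. Such points exist by Moret-Bailly's theorem [BLGGT, Proposition 3.1.1].

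Take one such point. Make a soluble totally real extension, split above $l'$ and preserving the disjointness, so that $\bar\sigma$ is trivial above $p$ and there are at least as many $p$-adic places as given flags. Assign a flag to each $p$-adic place $v$, using them all. The group $\mathrm{Sp}_{2n}(k)$ acts on the $K_v$-points of $\mathcal T$ above $t$, and it is transitive on self-dual flags. So at one of these points the ordinary flag reduces to the assigned flag.

For any $m$, the $G_v$-module $V_t/\lambda^m$ with its level structure is locally constant on $\mathcal T(K_v)$, because it comes from a finite étale cover. For an ordinary fibre of weight zero, the flag is given by eigenspaces of a fixed inertia element with fixed distinct eigenvalues. Its reduction is therefore determined by $V_t/\lambda^m$ for $m$ large.

Apply Moret-Bailly's theorem again. Use small neighbourhoods of the chosen points above $p$, and of the original point above $l'$ and $\infty$. The resulting fibre is the required $\sigma_0$. ∎

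### 4.5. The pro-modularity of universal lifting rings

*Proof of Theorem 1.0.2.*

*Step I: passage to rank $2n$.* Since $F\not\subset K(\zeta_p)$, we can choose a CM quadratic extension $\widetilde F/K$ such that $F$, $\widetilde F$ and $K(\zeta_p)$ are linearly disjoint over $K$. All base changes below are totally real and linearly disjoint from $F\widetilde F(\zeta_p)$.

Choose a de Rham character $\xi$ of $G_F$ with $\xi\xi^c=\epsilon^{-n}$ [BLGGT, Lemma A.2.5]. For a polarized representation $r=(\rho,B)$ on $V$, put
$$\sigma(r)=\operatorname{Ind}_{G_F}^{G_K}(\rho\otimes\xi)=V\oplus cV.$$
Declare $V$ and $cV$ isotropic and set $\langle x,cy\rangle=B(x,y)$ for $x,y\in V$. This defines a symplectic form with multiplier $\epsilon^{1-2n}$. The restriction of $\sigma(r)$ to $G_{\widetilde F}$, with the pairing $\langle x,cy\rangle$, is a polarized representation $\tilde r$ of rank $2n$.

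A flag on $V$ extends uniquely to a self-dual flag on $V\oplus cV$. Transverse flags extend to transverse flags. Indeed, for the form $\langle x,c'y\rangle$, each step of the extended flag is an orthogonal sum of non-degenerate subspaces of $V$ and $cV$.

*Step II: the base change.* There are finitely many forms $\bar B_{c'}$. For $k$ large, we can therefore choose $n(n-1)+1$ transverse flags, any $n$ of whose first lines span. Apply Proposition 4.4.1 to $\sigma(\bar r)$ and the extensions of these flags.

Enlarge $S$ to contain the ramification of $\sigma_0$, $\xi$ and $\widetilde F$. By a soluble extension with prescribed completions [CHT, Lemma 4.1.2], make the data of ranks $n$ and $2n$ both standard, and make $\sigma_0$ unipotently ramified at $S^p$. Then pass to a cyclotomic layer above which no $p$-adic place splits. We now have well placed flags in rank $n$. The ordinary flags of $\sigma_0$ lift their extensions.

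Apply Theorem 3.1.1 to the direct sum of the two adjoint representations and the trivial module $k$. As local conditions, take the two nilradicals and $k$. The ratios $d_v/d$ do not change in admissible extensions. So we may assume that a common bound $s$ for both problems, as in §3.2, is as small as we wish compared with $\min_vd_v$.

This is the field $K'$ of the theorem, and we rename it $K$. Rings of rank $2n$ carry a tilde. Step I gives a map $\widetilde R^{\rm ord}\to R^{\rm ord}$.

*Step III: a generic prime on each component.* By soluble base change, $\sigma_0$ gives a point of $\widetilde R^{\rm ord}$ lying over a point of $\widetilde{\mathbb T}^{\rm ord}$. By (H1), the latter lies on a component of dimension $1+2nd$. By Proposition 2.1.3, there is a prime $\mathfrak y$ of $\widetilde R^{\rm ord}$ of dimension at least $1+2nd$ lying over the generic point of that component.

By Proposition 3.2.2, $\widetilde R^{\rm ord}$ is a quotient of a power series ring $\mathcal O[[\underline x]]$ in which the preimage of $\mathfrak y$ has height $O(s)$. Add variables to obtain a surjection $\mathcal O[[\underline x,\underline y]]\to R^{\rm ord}$.

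Let $\mathfrak c$ be any minimal prime of $R$. In the regular ring $\mathcal O[[\underline x,\underline y]]$, Serre's intersection inequality [Ser, Chapter V, Theorem 3] and Proposition 3.2.4(1) give
$$\dim R^{\rm ord}/(\mathfrak c,\mathfrak y)\ge nd-O(s).$$
Imposing $\varpi=0$, and $\rho|_{G_v}=1$ for $v\in S^p$, costs at most $1+2n^2|S^p|$ further dimensions. By Proposition 3.2.2, the resulting closed set contains a generic prime $\mathfrak p$.

Choose $\mathfrak q\subset\mathfrak p$ as in Proposition 3.2.4(2), and let $A$ be the image of $P^{\rm ord}$ in $R^{\rm ord}/\mathfrak q$. Propositions 3.2.3 and 2.1.3 give $\dim A\ge1+nd$.

*Step IV: patching.* Choose a soluble extension $K''/K$ over which $\tilde r_{\mathfrak q}$ satisfies the two local hypotheses of Theorem 4.2.2. At $S^p$, take completions with enough tame ramification. At $v\mid p$, take a cyclic extension of degree $|\mu_{p^\infty}(K_v)|$ disjoint from $K_v(\mu_{p^\infty})$. Its norm kills all $p$-power roots of unity. Put $\widetilde F''=\widetilde FK''$.

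We claim that $\mathfrak p$ contracts to a nice prime of rank $2n$ over $\widetilde F''$. The classical points of the Hida family under $\mathfrak y$ that stay irreducible over $\widetilde F''$ are dense. By soluble base change, the restriction of this family lies in the ordinary Hecke algebra over $\widetilde F''$. Conditions (3) and (4) of Definition 4.2.1 follow from the choice of $\mathfrak p$.

Put $H=G_{\widetilde F''(\zeta_{p^\infty})}$ and $H_0=H\cap G_F$, a subgroup of index two. By Proposition 3.2.3, the image of every open subgroup of $H_0$ under $\rho_{\mathfrak p}\otimes\bar\xi$ is dense in $\mathrm{GL}_n$. On $H_0$, the representation $\sigma(r_{\mathfrak p})$ is the sum of this representation and its dual. These are irreducible and non-isomorphic, so $\sigma(r_{\mathfrak p})|_H$ is absolutely irreducible.

On $H_0$, the eigenvalues are those of a matrix $X$ together with their inverses. On $H\setminus H_0$, they are the square roots of the eigenvalues of a scalar multiple of $X\,{}^tX^{-1}$. In both cases $X$ runs over a Zariski dense subset of $\mathrm{GL}_n$ as the element runs over any non-empty open set. The eigenvalues are distinct for general $X$, as diagonal and antidiagonal matrices respectively show. This proves (1). Condition (2) follows from the same density, on an open subset of $G_{F\widetilde F''}$ where $\bar\epsilon$ is constant and different from $1$.

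By Theorem 4.2.2, the ordinary Hecke algebra $\mathbb T''$ over $\widetilde F''$, with its auxiliary level, maps to $R^{\rm ord}/\mathfrak q$. The characteristic polynomials and diagonal characters of $\sigma(r)$ are expressed in terms of those of $r$. So the image lies in $A$.

*Step V: a good point.* We show that $A$ is finite over $\Lambda$. A prime of $A$ above $\mathfrak m_\Lambda$ contracts to the maximal ideal of $\mathbb T''$, by (H1). The semisimple representation at this prime therefore has finite image. Its characteristic polynomials and the values of the $\psi_{v,i}$ are then algebraic over $k$, so they lie in $k$. These elements generate $A$ topologically, so the prime is maximal. This proves finiteness.

Since $\dim A\ge1+nd$, the scheme $\operatorname{Spec}A$ surjects onto a component of $\operatorname{Spec}\Lambda$. Consider the algebraic weights $\psi_{v,i}=\prod_\tau\tau^{-k_{\tau,i}}$ on this component for which the gaps $k_{\tau,i+1}-k_{\tau,i}$ are large and rapidly growing, and all $k_{\tau,n}$ are very negative. Lying on the component is a congruence condition on the $k_{\tau,i}$, so these weights are Zariski dense. Irreducibility on $G_1$ is an open condition, and it holds at $\mathfrak p$. So there is a point $x$ of $A[1/p]$ of such a weight at which $\rho_x|_{G_1}$ is absolutely irreducible.

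By Lemma 2.1.2, $\rho_x|_{G_v}$ is upper triangular with diagonal characters $\psi_{v,i}$. The gaps are large, so it is crystalline and satisfies (3) and (4) of Definition 4.3.2. By the remark after that definition, $\rho_x$ is irreducible on every open subgroup.

The corresponding point of $\mathbb T''$ has locally algebraic dominant weight, because the $k_{\tau,n}$ are very negative. Its representation is irreducible, since $\rho_x\otimes\xi$ and its conjugate have different weights. By (H3), the induction of $\rho_x\otimes\xi$ from $G_{F\widetilde F''}$ to $G_{\widetilde F''}$ is automorphic. Hence $\rho_x|_{G_{F\widetilde F''}}$ is automorphic [BLGGT, Lemma 2.2.4]. By soluble descent [BLGHT, Lemma 1.4], so is $\rho_x$. Thus $x$ is good.

*Step VI: conclusion.* The representation at $\mathfrak c$ is absolutely irreducible, since this holds at $\mathfrak p$. By the flatness in Proposition 2.1.3, the contraction $\mathfrak c_0$ of $\mathfrak c$ is a minimal prime of $P$. Its component contains $x$.

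By Proposition 4.3.3, $P_{\mathfrak c_0}$ is a field of characteristic zero, $\dim P/\mathfrak c_0=1+d\,n(n+1)/2$, and good points are dense in $V(\mathfrak c_0)$. This proves (2), and it shows that $\mathfrak c$ is pro-modular.

By Proposition 2.1.3 again, $R_{\mathfrak c}$ is a field and $\dim R/\mathfrak c=1+n^2+d\,n(n+1)/2$. This holds for every minimal prime, so (3.4) presents $R$ as a complete intersection. In particular $R$ has no embedded primes. It is therefore reduced and $\mathcal O$-flat, which proves (1). The kernel of $P\to\mathbb T$ maps into every minimal prime of the reduced ring $R$, so it maps to zero. This proves (3).

Finally, we enlarged $S$ in Step II. The lifting ring for the original set is a quotient of $R$ and also has a presentation of the form (3.4). Its components are therefore components of $R$, and it is reduced at their generic points. The good points on the corresponding components of $P$ are unramified outside the original set. The last two paragraphs thus apply to this ring as well. ∎
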